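# Rigorous renormalization of the random-bond Potts model on the diamond lattice: the Harris criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Harris criterion for the ferromagnetic $q$-state Potts model with independent random couplings on the diamond hierarchical lattice. The pure model has $d\nu=2$ at $q_c=4+2\sqrt2$. For $q<q_c$, weak disorder changes neither $\nu$ nor the near-critical scaling limit. At $q_c$ it produces a logarithmic correction, which we compute. For every $q>q_c$ and disorder of any strength, the critical point stays random at all scales, the correlation length diverges faster than a power strictly larger than $2/d$, and the specific heat becomes continuous. We construct a random renormalization group fixed point for every $q>q_c$. For $q$ near $q_c$ we show that one such fixed point attracts all weak disorder and we find its exponent, confirming a picture proposed by Derrida and Gardner in 1984. The method combines a renormalization group with space dependent couplings and an infinite-dimensional Kœnigs linearization.

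**Contents.** 1. Introduction. 2. Preliminaries. 3. Formal statement of the results. 4. Definition of the extended RG. 5. Preliminary estimates. 6. The main estimates on a single RG step. 7. The random fixed point and local analysis of the RG. 8. Partial linearization. 9. Control of the thermal derivative. 10. Computation of the exponents and end of the proofs.

## 1. Introduction

The Harris criterion [12] has guided the study of disordered systems for fifty years, but little of it has been proved. It says that weak quenched disorder is irrelevant at a critical point with $d\nu>2$ and relevant at one with $d\nu<2$. Here $d$ is the dimension and $\nu$ is the correlation length exponent of the pure system. In the relevant case the renormalization group (RG) should flow to a new, random, fixed point with $d\nu>2$ and finite specific heat, at which observables do not self-average [2].

The rigorous results known to us are the following. Chayes, Chayes, Fisher and Spencer [7] proved $d\nu\ge2$ for a finite-size scaling length in disordered systems. Aizenman and Wehr [3] proved the rounding of first order transitions in two dimensions. Relevance and irrelevance are established for pinning models [4, 10, 11], without an identification of the new critical behaviour. A recent preprint [18] shows that interfaces of the weakly disordered planar Ising model, a marginal case, still converge to $\mathrm{SLE}_3$. On hierarchical lattices there is work on spin glasses [8, 19], on directed polymers [16] and on homogeneous percolation [5]. We know of no finite-dimensional ferromagnet with independent bond disorder for which a random critical fixed point has been constructed and its exponent established.

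We study the Potts model on the diamond lattice, where the Migdal–Kadanoff recursion is exact [13]. It has long been the test case for the criterion. Kinzel and Domany [14] and Andelman and Berker [6] found a random fixed point by approximate and numerical methods. Derrida and Gardner [9] computed it as a formal expansion in $q-q_c$, using the moments of the couplings. The picture, and its first order expansion, are theirs. We supply proofs, together with several statements that need no small parameter.

Our method comes from the work of Abdesselam, Chandra and Guadagni [1] on a composite field in a $p$-adic field theory. We take two ideas from it. The first is to let the couplings depend on position and to follow a deviation located at one point. Such a deviation contracts, and a bulk eigenvalue is the point eigenvalue times the number of sub-blocks. The second is to pass from eigenvalues to observables through a limit $\lim RG^n(v+\alpha^{-n}w)$, an infinite-dimensional version of the theorem of Kœnigs [15].

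In [1] the position dependence comes from a test function. Here it is random, and the RG acts on probability laws. The difference between two trajectories is then transported exactly by an average of point deviation maps, and these are Möbius transformations. This has three consequences. The maps have bounded distortion, which gives estimates for disorder of any strength. The Kœnigs coordinate of the pure point map is explicit, and it diagonalizes the linearized RG on moments. Finally, the infinite-dimensional Kœnigs limit exists along any convergent critical trajectory, even at $q_c$, where the fixed point is not hyperbolic.

Two other ideas are borrowed. The identity behind Lemma 2 is a version of an inequality of Moore and Shannon [17]. The use of Bessel's inequality in §9 is a form of the argument of [7], which we make strict.

We do not prove that critical trajectories converge when the disorder is strong or when $q$ is far above $q_c$. The interval of $q$ in Part 3) of Theorem 2 is not explicit, whereas Theorem 1 covers every integer $q\ge7$. We do not treat magnetic exponents or Euclidean lattices.

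## 2. Preliminaries

### 2.1. The model

Fix a real number $q\ge1$. The graph $\mathbb D_0$ is one edge joining two roots. The graph $\mathbb D_{n+1}$ has two parallel branches, each made of two copies of $\mathbb D_n$ in series. Thus $\mathbb D_n$ has $4^n$ edges and its roots are at distance $2^n$, so $d=2$.

The edges carry independent copies $J_e$ of a random variable $J>0$. We always assume that $J$ is *admissible*, meaning $\mathbb EJ+\mathbb E|\log J|<\infty$. A set of edges $\omega$ with $k(\omega)$ clusters has weight
$$q^{k(\omega)}\prod_{e\in\omega}(e^{\beta J_e}-1).$$
Let $Z_n$ be the total weight. Let $t_n(\beta)$ be the probability, given the couplings, that $\omega$ connects the roots. For integer $q$, $Z_n$ is the Potts partition function, and the two root spins agree with probability $(1+(q-1)t_n)/q$.

We use the duality involution
$$\iota(t)=\frac{1-t}{1+(q-1)t}.$$
The free energy, the inverse correlation length and the interface tension are
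$$f=\lim4^{-n}\,\mathbb E\log Z_n,\qquad m=-\lim2^{-n}\,\mathbb E\log t_n,\qquad \sigma=-\lim2^{-n}\,\mathbb E\log\iota(t_n).$$
These limits exist by §4.1. The specific heat is $\beta^2f''(\beta)$. We put $M=m+\sigma$.

### 2.2. The pure model

Let $\tau\in(0,1)$ solve $\tau=\iota(\tau^2)$, that is, $q\tau^3=(1-\tau)(1-\tau^2)$. Define
$$\theta=\frac1{1+\tau},\qquad \gamma=1-\tau-\tau^2=(q-1)\tau^3,\qquad \varepsilon=2\theta^2-1,\qquad B=\theta^2\big(4\gamma-(1-\gamma)^2\big).$$
The pure exponent is $\nu_{\rm p}=\log2/\log(4\theta^2)$. The number $\theta$ increases with $q$, and $2\theta>1.23$. Both $\varepsilon$ and $1-\nu_{\rm p}$ have the sign of $q-q_c$, where $q_c=4+2\sqrt2$. At $q_c$,
$$\theta=1/\sqrt2,\qquad\gamma=\sqrt2-1,\qquad B=4\sqrt2-5>0.65 .$$

### 2.3. Conventions

A *law* is a probability measure on $[0,1]$. Laws carry the weak topology, which is compact, and the stochastic order $\le$. We write $\mu(F)=\int F\,d\mu$, and $\mu(t)$ for the mean. The letters $c,C$ denote positive constants. They may depend on $q$ and $J$, except where we state otherwise. The notation $x\asymp x'$ means $cx'\le x\le Cx'$.

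## 3. Formal statement of the results

**Theorem 1 (disorder of any strength).**

1) For every $q\ge1$ and every $J$ there is $\beta_c\in(0,\infty)$ such that $m>0$ exactly when $\beta<\beta_c$, and $\sigma>0$ exactly when $\beta>\beta_c$. The laws of $t_n(\beta_c)$ are tight in the open interval $(0,1)$.

For every $q>q_c$ there are $c_1>0$ and $\nu_1>1$, depending only on $q$, such that Parts 2)–4) hold for every non-constant $J$.

2) $\liminf_n\operatorname{Var}t_n(\beta_c)\ge c_1$.

3) $M(\beta)\le C|\beta-\beta_c|^{\nu_1}$ near $\beta_c$. For constant $J$ one has instead $M\asymp|\beta-\beta_c|^{\nu_{\rm p}}$, with $\nu_{\rm p}<1$.

4) $f$ is of class $C^2$ on $(0,\infty)$. For constant $J$ it is not.

5) For every $q>q_c$ there is a non-constant admissible $J_*$ with $\beta_c=1$ for which the law of $t_n(1)$ does not depend on $n$. For this disorder, $M\asymp|\beta-1|^{\nu}$ near $\beta=1$, for some $\nu\in[\nu_1,\infty)$.

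**Theorem 2 (weak disorder).** There exists $q_1>q_c$ such that, for each $q\in[1,q_1]$, one can find a law $\mu_*$ and $s_0>0$ with the following properties. For every non-constant $J$ with $\mathbb E(J-1)^2\le s_0$, the variable $t_n(\beta_c)$ converges in law to $\mu_*$. Moreover, as $\beta\to\beta_c$:

1) If $q<q_c$, then $\mu_*=\delta_\tau$ and $M\asymp|\beta-\beta_c|^{\nu_{\rm p}}$.

2) If $q=q_c$, then $\mu_*=\delta_\tau$ and
$$M\asymp|\beta-\beta_c|\;\big|\log|\beta-\beta_c|\big|^{-(3+\sqrt2)/7}.$$

3) If $q>q_c$, then $\mu_*$ is not a point mass and $M\asymp|\beta-\beta_c|^{\nu}$. The exponent depends only on $q$, and
$$\nu-1=\frac{2\sqrt2-1}{7}\,(1-\nu_{\rm p})+O\big((1-\nu_{\rm p})^2\big).$$

4) In all three cases there are numbers $a_n=a_n(J)\to\infty$ such that $t_n(\beta_c+w/a_n)$ converges in law, for every real $w$, to a law $\Psi(w)$ independent of $J$. One has $\Psi(w)\neq\mu_*$ for $w\ne0$. For $q\le q_c$, $\Psi$ is the scaling limit of the pure model.

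## 4. Definition of the extended RG

### 4.1. Algebraic definition

Let $\delta$ be the indicator that two neighbouring spins agree. A bond of strength $K$ has weight
$$e^{K\delta}=\frac{e^K+q-1}{q}\,\big[1+t(q\delta-1)\big],\qquad t=\iota(e^{-K}).$$
For two brackets in series, summing over the middle spin multiplies the two values of $t$ and gives a factor $q$. For two brackets in parallel, with parameters $t$ and $t'$, the values of $\iota$ multiply and there is a factor $1+(q-1)tt'$. The resulting identities are rational in $q$, so they hold for all real $q\ge1$.

Put $h(t,T)=\iota(tT)$. Then $t_0=\iota(e^{-\beta J})$ and
$$t_{n+1}=h\big(h(t^1,t^2),h(t^3,t^4)\big),\tag{1}$$
where $t^1,\dots,t^4$ are the values of $t_n$ in the four sub-blocks. Collecting the factors gives
$$f=\mathbb E\log\frac{e^{\beta J}+q-1}{q}+\sum_{n\ge0}4^{-n-1}\,\mathbb E\log\Big[q^2\big(1+(q-1)t_n^1t_n^2t_n^3t_n^4\big)\Big].\tag{2}$$
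From (1),
$$t_{n+1}\ge\max(t^1t^2,t^3t^4),\qquad \iota(t_{n+1})\ge\max\big(\iota(t^1),\iota(t^2)\big)\max\big(\iota(t^3),\iota(t^4)\big).\tag{3}$$
Hence the sequences defining $m$ and $\sigma$ are non-increasing in $n$. Also $m$ is non-increasing and $\sigma$ is non-decreasing in $\beta$.

Let $H\mu$ be the law of $h(t,T)$ when $t$ and $T$ are independent with law $\mu$. The map $H$ is continuous and reverses the order. The full RG step is $R=H^2$. If $\mu^\beta$ is the law of $t_0(\beta)$, then $t_n(\beta)$ has law $R^n\mu^\beta$.

### 4.2. Point deviations

The effect of one bond whose neighbour has law $\mu$ is described by
$$P_\mu F(t)=\int F(h(t,T))\,\mu(dT).$$
Since $h$ is symmetric, we have the exact identity
$$H\mu(F)-H\tilde\mu(F)=2(\mu-\tilde\mu)(P_{\bar\mu}F),\qquad\bar\mu=\tfrac12(\mu+\tilde\mu).\tag{4}$$
Moreover $(P_\mu F)'=-Q_\mu F'$, where $Q_\mu$ is the positive operator
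$$Q_\mu G(t)=\int\frac{qT}{(1+(q-1)tT)^2}\,G(h(t,T))\,\mu(dT).$$
Define
$$\Lambda_k(\mu)=\max_{[0,1]}\;2^kQ_\mu Q_{H\mu}\cdots Q_{H^{k-1}\mu}1 .$$
Then $\Lambda_1(\mu)\le2q\,\mu(t)$ and $\Lambda_{j+k}(\mu)\le\Lambda_j(\mu)\Lambda_k(H^j\mu)$.

Consider a curve of laws through $\mu$ whose derivative is $F\mapsto\dot\rho_0(F')$, with $\dot\rho_0$ a positive measure. By (4), its image under $H^k$ has derivative $F\mapsto\dot\rho_k(F')$, where
$$\dot\rho_k=(-2)^k\,\dot\rho_0\,Q_\mu\cdots Q_{H^{k-1}\mu}.\tag{5}$$
This applies to $\beta\mapsto\mu^\beta$, with $\dot\rho_0(G)=\mathbb E[G(t_0)\,\partial_\beta t_0]$. The first two $\beta$-derivatives of $t_0$ are bounded uniformly in $J$, for $\beta$ in compact subsets of $(0,\infty)$.

### 4.3. Functional spaces

Let $\Omega\subset\mathbb C$ be the open disc with diameter $\big(-\frac1{2q},\frac{2q+1}{q+1}\big)$. It contains $[0,1]$. The map $\iota$ exchanges the ends of this diameter and has no pole in $\overline\Omega$, so it preserves $\Omega$. Therefore $h(\cdot,T)$ maps $\Omega$ into itself for $T\in[0,1]$, and into a compact subset when $T<1$. The same maps preserve the larger interval $I=(-1/q,\,q+1)$.

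For a linear functional $\eta$ on $H^\infty(\Omega)$ put
$$\|\eta\|=\sup\{|\eta(F)|:\ \sup_\Omega|F|\le1\}.$$
By Montel's theorem this norm induces the weak topology on laws. By (4), $\|H\mu-H\tilde\mu\|\le2\|\mu-\tilde\mu\|$.

Let $\mathcal C$ be the cone of functions $\int(1-\zeta t)^{-2}\varsigma(d\zeta)$, where $\varsigma$ is a finite positive measure on $[-q,1/(q+1)]$. It is generated by the functions $|g'|$, for real Möbius maps $g$ without a pole in $I$. It contains the constant $1$, and it separates signed measures on $[0,1]$, as one sees by expanding in $\zeta$.

**Lemma 1.** The following hold, with constants depending only on $q$.

1) $Q_\mu\mathcal C\subset\mathcal C$ for every law $\mu$.

2) For $G\in\mathcal C$ one has $\sup_\Omega|G|\le C\min_{[0,1]}G$. The set $\{G\in\mathcal C:G(0)=1\}$ is convex and compact in $C[0,1]$.

3) Every composition $g$ of maps $h(\cdot,T)$ satisfies $|g'|\le C$ and $|g''|\le C|g'|$ on $[0,1]$.

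**Proof:** If $g$ has no pole in $I$, then neither has $g\circ h(\cdot,T)$. The chain rule gives 1). The poles $1/\zeta$ stay at a positive distance from $\overline\Omega$, which gives 2). In 3) we have $|g'|\in\mathcal C$ and $\int_0^1|g'|\le1$, so 2) and Cauchy's estimate apply. ∎

In particular the measure (5) has constant sign, and its total mass is $\asymp\dot\rho_0(1)\Lambda_k(\mu)$.

## 5. Preliminary estimates

### 5.1. The two phases

We have $H\mu(\iota)=\mu(t)^2$. Also $\iota(tT)\le1-tT\le q\,\iota(t)+q\,\iota(T)$, so $H\mu(t)\le2q\,\mu(\iota)$. Hence
$$R\mu(t)\le2q\,\mu(t)^2,\qquad R\mu(\iota)\le4q^2\mu(\iota)^2.\tag{6}$$
Let $\mathcal U$ be the open set of laws with $\min(\mu(t),\mu(\iota))<1/(8q^3)$. It is invariant under $R$. On $\mathcal U$,
$$\Lambda_2(\mu)\le8q^3\mu(t)\mu(\iota)\le1 .$$

Let $\mathcal B_0$ and $\mathcal B_1$ be the basins of $\delta_0$ and $\delta_1$ under $R$. By (6) they are open, and their union is $\bigcup_nR^{-n}\mathcal U$. The first is a decreasing set and the second is an increasing set.

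Their complement $\mathcal N$ is the *critical surface*. It is compact and invariant under $H$, and $\mu(t)\ge1/(2q)$ on $\mathcal N$.

On laws carried by $\{0,1\}$, the map $R$ changes the mass at $1$ by $p\mapsto1-(1-p^2)^2$. The only such law in $\mathcal N$ is therefore the percolation law
$$\mathsf p=p_c\delta_1+(1-p_c)\delta_0,\qquad p_c=(\sqrt5-1)/2 .$$

### 5.2. The critical surface

**Lemma 2.** If $\mu\in\mathcal N$ and $\mu\neq\mathsf p$, then $\inf_kH^k\mu\big(t(1-t)\big)>0$, and $\Lambda_k(\mu)$ grows at least exponentially.

**Proof:** Let $\varphi(t)=t\,\iota(t)$. Then $\varphi\circ\iota=\varphi$ and $\varphi\asymp t(1-t)$. From $1-tT\ge T(1-t)+t(1-T)$ we get $\varphi(tT)\ge T^2\varphi(t)+t^2\varphi(T)$. Therefore
$$H\mu(\varphi)\ge2\mu(t^2)\,\mu(\varphi).\tag{7}$$
On $\mathcal N$ the factor $2\mu(t^2)$ is bounded below. Since $2p_c>1$, compactness shows that it exceeds $1$ whenever $\mu\in\mathcal N$ and $\mu(\varphi)$ is small. This proves the first claim.

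Now put $\pi_\mu=t(1-t)\mu(dt)$. Symmetrize in $t$ and $T$, and use $2-t-T=(1-tT)+(1-t)(1-T)$. This gives
$$2\pi_\mu(Q_\mu G)=\pi_{H\mu}(G)+\iint\frac{q\,tT(1-t)(1-T)}{(1+(q-1)tT)^2}\,G(h(t,T))\,\mu(dt)\mu(dT).$$
For $G\in\mathcal C$, Lemma 1 shows that the right side is at least $(1+c\,\pi_\mu(1)^2)\,\pi_{H\mu}(G)$. Iterate this inequality and use the first claim. ∎

**Lemma 3.** Two distinct laws in $\mathcal N$ are never stochastically ordered.

**Proof:** Suppose $\mu\le\tilde\mu$ are distinct and belong to $\mathcal N$. The mixtures $\mu^{(s)}=(1-s)\mu+s\tilde\mu$ lie between them, so they belong to $\mathcal N$. For $0<s<1$ they differ from $\mathsf p$. The curve $s\mapsto\mu^{(s)}$ has a fixed nonzero positive $\dot\rho_0$. By (5),
$$1\ge|H^k\tilde\mu(t)-H^k\mu(t)|\ge c\int_0^1\Lambda_k(\mu^{(s)})\,ds .$$
By Lemma 2 and Fatou's lemma, the right side tends to infinity. This is a contradiction. ∎

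In particular $\delta_\tau$ is the only point mass in $\mathcal N$. The curve $\mu^\beta$ is continuous and strictly increasing, and it runs from $\delta_0$ to $\delta_1$. So there is exactly one $\beta_c$ with $\mu^{\beta_c}\in\mathcal N$. We have $\mu^\beta\in\mathcal B_0$ below $\beta_c$ and $\mu^\beta\in\mathcal B_1$ above it.

**Lemma 4.** If $\mu\in\mathcal N$ and $\mu\ne\mathsf p$, then no limit point of $R^n\mu$ has an atom at $0$ or at $1$.

**Proof:** The set $\mathcal L$ of limit points is a compact subset of $\mathcal N$ with $R\mathcal L=\mathcal L$. By Lemma 2 it does not contain $\mathsf p$. A law with mass at least $1-p_c$ at $0$ is below $\mathsf p$, so by Lemma 3 it is not in $\mathcal L$.

The mass at $0$ is upper semicontinuous. It therefore attains a maximum $x<1-p_c$ on $\mathcal L$. Under $R$ this mass changes by the increasing map $x\mapsto(1-(1-x)^2)^2$, which lies strictly below the diagonal on $(0,1-p_c)$. Since $R\mathcal L=\mathcal L$, we get $x=0$.

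Apply the same argument to $H\mu$. For any law, the mass at $0$ of its image under $H$ is the square of its mass at $1$. This excludes atoms at $1$. ∎

### 5.3. Bounds on the correlation length

**Lemma 5.** There is $c_0>0$ such that the following hold for $\beta\in[\beta_c/2,2\beta_c]$.

1) If $|\mathbb Et_j(\beta)-\mathbb Et_j(\beta_c)|\le c_0$ for all $j\le n$, then $M(\beta)\le C2^{-n}$.

2) If $R^n\mu^\beta\in\mathcal U$, then $M(\beta)\ge2^{-n}\log2$. This part holds for every $\beta$.

**Proof:** Let $X_j$ denote either $-\log t_j(\beta)$ or $-\log\iota(t_j(\beta))$, and put $p_j(x)=4\,\mathbb P(X_j>x)$. In both cases (3) gives
$$p_{j+1}(2x)\le p_j(x)^2.\tag{8}$$
By Lemma 4 the laws of $t_j(\beta_c)$ are tight in $(0,1)$. By monotonicity in $\beta$, the hypothesis says that $\mathbb E|t_j(\beta)-t_j(\beta_c)|\le c_0$. So for small $c_0$ there is $x_0$, independent of $n$ and $\beta$, with $p_j(x_0)\le1/2$ for all $j\le n$.

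Then (8) gives $p_n(2^kx_0)\le2^{-2^k}$ for $k\le n$. It also gives $p_n(2^nx)\le2^{1-2^n}p_0(x)$ for $x\ge x_0$. Integrating, $\mathbb EX_n\le C$. Since $2^{-n}\mathbb EX_n$ is non-increasing, 1) follows.

In case 2), (6) shows that one of the two means $\mathbb Et_{n+k}$ and $\mathbb E\iota(t_{n+k})$ is at most $2^{-2^k}$ for all $k$. Apply Jensen's inequality. ∎

Part 1) of the lemma gives $M(\beta_c)=0$. Its proof of Part 2) gives $m>0$ below $\beta_c$ and $\sigma>0$ above. With the monotonicity of $m$ and $\sigma$ and with Lemma 4, this proves Part 1) of Theorem 1.

## 6. The main estimates on a single RG step

### 6.1. The Kœnigs coordinate of a point deviation

Put
$$y(t)=\frac{t-\tau}{\tau+\gamma t}.$$
This Möbius map has no pole in $I$, and it sends $[0,1]$ onto $[-1,\theta]$. We regard functions on $\Omega$ as functions of $y$.

Using $\tau^2+\gamma=1-\tau$ and $(q-1)\tau^3=\gamma$, one finds
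$$y(\iota(s))=-\theta\,\frac{s/\tau^2-1}{1+\gamma s/\tau^2}.$$
Now write $y=y(t)$ and $Y=y(T)$, and substitute $t/\tau=(1+y)/(1-\gamma y)$, with the same formula for $T$. The result is
$$y(h(t,T))=-\theta\Big(y+\frac{Y\,p(y)}{1+\gamma yY}\Big),\qquad p(y)=(1+y)(1-\gamma y).\tag{9}$$
When the neighbour is pure, $Y=0$, and the map is exactly $y\mapsto-\theta y$. Thus the linearized RG at $\delta_\tau$ multiplies the $k$-th moment of $y$ by $2(-\theta)^k$. The Harris criterion concerns the case $k=2$.

### 6.2. Estimates on differences

For a functional $\eta$ on $H^\infty(\Omega)$ define
$$\eta_1=\eta(y),\qquad\eta_2=\eta(y^2),\qquad\eta_3=\sup\{|\eta(y^3F)|:\ \sup_\Omega|F|\le1\}.$$
If $\eta(1)=0$, Taylor's formula and the maximum principle give $\|\eta\|\asymp|\eta_1|+|\eta_2|+\eta_3$.

For a law $\mu$ we call these three quantities $u$, $v$ and $r$. Then $u^2\le v$ and $r\le v$, and $|\mu(y^3)|+\mu(y^4)\le Cr$. A superscript $+$ will denote a quantity after one application of $H$. In §6.2 and §7.2–7.3, the constants $C$ do not depend on $J$ and are uniform for $q$ in bounded sets.

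**Lemma 6.** Let $\mu$ be a law, let $\eta(1)=0$, and put $\eta^+=2\eta P_\mu$. Then
$$|\eta_1^++2\theta(1-\gamma v)\eta_1|\le Cv(|\eta_2|+\eta_3)+C(|u|+r)\|\eta\|,$$
$$|\eta_2^+-(2\theta^2-2Bv)\eta_2|\le Cv(|\eta_1|+\eta_3)+C(|u|+r)\|\eta\|,$$
$$\eta_3^+\le2\theta^3\eta_3+C(|u|+v)\|\eta\|.$$

**Proof:** Expand (9) and its square to third order in $Y$, with a remainder $O(Y^4)$ that is uniform on $\Omega$. Integrating against $\mu$ gives, in $H^\infty(\Omega)$,
$$P_\mu y=-\theta\big(y-\gamma v\,yp\big)+O(|u|+r),$$
$$P_\mu y^2=\theta^2\big(y^2+v(p^2-2\gamma y^2p)\big)+O(|u|+r).$$
The coefficient of $y$ in $yp$ is $1$. The coefficient of $y^2$ in $p^2-2\gamma y^2p$ is $(1-\gamma)^2-4\gamma$. The first two bounds follow.

Next let $F\in H^\infty(\Omega)$ have norm at most $1$. For $Y$ near $0$, the set $h(\Omega,T)$ lies in a fixed compact subset of $\Omega$. So $F(h(\cdot,T))$ differs from its first order Taylor polynomial in $Y$ by $O(Y^2)$. For the other values of $Y$ the same estimate holds by boundedness. Hence
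$$\sup_\Omega|P_\mu F-F(-\theta\,\cdot)|\le C(|u|+v).$$
Finally, the substitution $y\mapsto-\theta y$ preserves $\Omega$ and sends $y^3F(y)$ to $-\theta^3y^3F(-\theta y)$. This gives the third bound. ∎

Apply the lemma through (4) to the pair $\mu,\delta_\tau$, whose average has moments $u/2$, $v/2$, $r/2$. We obtain
$$\begin{aligned}|u^++2\theta u|&\le C(|u|+v)^2,\\ |v^+-(1+\varepsilon-Bv)v|&\le C(|u|+v)(|u|+r),\\ r^+&\le2\theta^3r+C(|u|+v)^2 .\end{aligned}\tag{10}$$

### 6.3. Repulsion from the pure fixed point

**Lemma 7.** Let $q>q_c$. There are $0<v_2\le v_1$, depending only on $q$, such that $v^+\ge(1+\varepsilon/2)v$ when $v\le v_1$, and $v^+\ge v_2$ when $v\ge v_2$.

**Proof:** The square of the bracket in (9) is smooth and symmetric on $[-1,\theta]^2$. It equals $y^2$ when $Y=0$. It therefore has the form
$$y^2+Y^2+2yY+y^2Yk(y)+yY^2k(Y)+O(y^2Y^2),$$
with $k$ bounded. Integrating, and using $|u|\le\sqrt v$, we get $v^+\ge(1+\varepsilon-C\sqrt v)v$. This defines $v_1$.

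Now $H\mu=\delta_\tau$ only when $\mu=\delta_\tau$. By compactness, $v^+$ is bounded below on $\{v\ge v_1\}$. Choose $v_2\le v_1$ below this bound. ∎

## 7. The random fixed point and local analysis of the RG

### 7.1. Existence for all $q>q_c$

**Proposition 1.** For every $q>q_c$, the map $H$ has a fixed point $\mu_*$ which is not a point mass and has no atom at $0$ or $1$. It equals $\mu^1$ for an admissible $J_*$.

**Proof:** Fix $b\in(0,1)$ with $b\ne\tau$. For $0<s<1$, the Schauder–Tychonoff theorem gives a law $\mu$ with
$$\mu=(1-s)H\mu+s\delta_b .$$
It has $v>0$ and $v\ge(1-s)v^+$. By Lemma 7, $v>v_1$ when $s$ is small. It also has $\mu(\varphi)>0$, so (7) gives $2(1-s)\mu(t^2)\le1$.

Let $\mu_*$ be a limit point as $s\to0$. It is fixed by $H$, hence it lies in $\mathcal N$. It satisfies $v\ge v_1$ and $\mu_*(t^2)\le1/2<p_c$. So it is neither $\delta_\tau$ nor $\mathsf p$, and it is not a point mass. By Lemma 4 it has no atom at $0$ or $1$.

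Let $t$ have law $\mu_*$ and put $J_*=-\log\iota(t)$. By (8) and invariance, both $-\log t$ and $J_*$ have exponential tails. Since $J_*\ge t$, the variable $J_*$ is admissible. ∎

### 7.2. The critical trajectory at weak disorder

Let $u_k,v_k,r_k$ be the moments of $H^k\mu^\beta$.

**Proposition 2.** One can choose $q_1$ and $s_0$ so that, under the hypotheses of Theorem 2 and at $\beta=\beta_c$, one has $|u_k|\le Cv_k^2$ for all $k$, together with the following.

1) If $q<q_c$, then $v_k$ decays exponentially.

2) If $q\ge q_c$, then $r_k\le Cv_k^2$ for all large $k$.

3) If $q=q_c$, then $v_k=1/(Bk)+O(k^{-2}\log k)$.

4) If $q>q_c$, then $|v_k-\varepsilon/B|\le C\varepsilon^2$ for all large $k$.

**Proof:** We assume $\varepsilon\le0.01$, so that $2\theta^3<0.72$. Consider the region $|u|\le Kv^2$, with $v>0$ and $v$ small in terms of $K$. There (10) gives $v/2\le v^+\le1.02\,v$ and $|u^++2\theta u|\le4Cv^2$. Fix $K=40C$. Since $2\theta>1.23$, the boundary of the region is thrown outside:
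$$u=\pm Kv^2\quad\Longrightarrow\quad\mp u^+>K(v^+)^2.\tag{11}$$
Inside the region,
$$v^+=v\big(1+\varepsilon-Bv+O(r+v^2)\big),\qquad r^+\le0.72\,r+Cv^2.\tag{12}$$

We first show that $v_k$ stays small for as long as the trajectory stays in the region. If $q<q_c$ and $v_0$ is small in terms of $q$, then (12) gives exponential decay.

Suppose $q\ge q_c$, with $q$ close enough to $q_c$ that $B>0.6$. Put $W=\log v+Ar$, with $A$ a large constant. By (12),
$$W^+-W\le\varepsilon-v/2$$
for small $v$. So $W^+\le W$ when $v\ge2\varepsilon$, and $W^+\le\log(2\varepsilon)+C\varepsilon$ otherwise. By induction, $v_k\le C\max(v_0,\varepsilon)$.

We now locate $\beta_c$. Take a short interval centred at the pure critical value $-2\log\tau$. For $J=1$, the ratio $u_0/v_0^2$ is larger than $K$ in modulus at both ends of this interval, with opposite signs. The same is true for small $s_0$, and then $v_0$ is small on the whole interval. Also $v_0>0$, because $J$ is not constant.

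By (11) and the intermediate value theorem we can choose nested closed intervals $I_k$ with the following property. On $I_k$ the ratio $u_k/v_k^2$ stays in $[-K,K]$, and it takes the values $\pm K$ at the two ends. At a point of $\bigcap I_k$, $v_k$ is small for all $k$. That point lies on the critical surface, so it is $\beta_c$. This proves the bound on $u_k$ and Part 1).

For $q\ge q_c$ we have $v^+\ge0.99\,v$. So $z=r/v^2$ satisfies $z^+\le0.74\,z+C$, which gives Part 2). For large $k$, (12) becomes
$$v^+=v\big(1+\varepsilon-Bv+O(v^2)\big).$$
If $\varepsilon=0$, this reads $1/v^+=1/v+B+O(v)$, and Part 3) follows. If $\varepsilon>0$, compare with the two increasing maps $v\mapsto v(1+\varepsilon-Bv\pm Cv^2)$. Each has a fixed point $\varepsilon/B+O(\varepsilon^2)$ which attracts all small $v>0$. This gives Part 4). ∎

### 7.3. Convergence to the random fixed point

**Proposition 3.** For $q_c<q\le q_1$, with $q_1$ close enough to $q_c$, the trajectories of Proposition 2 converge exponentially fast in norm to a fixed point $\mu_*$ of $H$. It does not depend on $J$ and it is not a point mass.

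**Proof:** Take two trajectories which satisfy, for all large $k$,
$$v_k=\varepsilon/B+O(\varepsilon^2),\qquad|u_k|+r_k=O(\varepsilon^2).$$
Let $\eta$ be their difference at such a time, and put $x=|\eta_1|$, $e=|\eta_2|$, $z=\eta_3$. By (4) and Lemma 6,
$$\begin{aligned}x^+&\ge1.3\,x-C\varepsilon(e+z),\\ e^+&\le(1-\varepsilon+C\varepsilon^2)e+C\varepsilon(x+z),\\ z^+&\le0.8\,z+C\varepsilon(x+e).\end{aligned}$$
Suppose $x>10C\varepsilon(e+z)$ at some such time. Then $x^+\ge1.2\,x$, and for small $\varepsilon$ the same strict inequality holds at the next step. This would make $x$ unbounded, which is impossible.

So $x\le10C\varepsilon(e+z)$ at all large times. With a new constant $C$,
$$e^+\le(1-\varepsilon+C\varepsilon^2)e+C\varepsilon z,\qquad z^+\le0.85\,z+C\varepsilon e .$$
For small $\varepsilon$, the quantity $e+10C\varepsilon z$ therefore contracts by the factor $1-\varepsilon/2$ at each step. Thus $\|\eta\|$ decays exponentially.

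Applied to a trajectory and its shift by one step, this gives exponential convergence to a fixed point. Applied to two choices of $J$, it shows that the limits agree. The limit has $v\asymp\varepsilon$ and $u=O(\varepsilon^2)$, so its variance is positive. ∎

## 8. Partial linearization

In this section we assume only that $\xi_n=R^n\mu^{\beta_c}$ converges to a fixed point $\mu_*$ of $H$. By Lemma 4, $\mu_*$ is carried by $(0,1)$.

**Lemma 8.** There are $\Lambda>1$ and $G_*\in\mathcal C$ with $G_*(0)=1$ and $2Q_{\mu_*}G_*=\Lambda G_*$. For $G\in\mathcal C$, the functions
$$\Lambda^{-k}(2Q_{\mu_*})^kG/G_*$$
converge to a constant $\rho_*(G)$. The convergence is uniform on $[0,1]$ and over all $G$ with $G(0)=1$.

**Proof:** The eigenfunction exists by Lemma 1 and Schauder's theorem. Lemma 2 gives $\Lambda>1$.

The operator $SF=2Q_{\mu_*}(G_*F)/(\Lambda G_*)$ is a Markov operator, and the functions in the statement are $F_k=S^k(G/G_*)$. They are bounded and $F_kG_*\in\mathcal C$, so they are equicontinuous. Their maxima decrease to a number $M_+$ and their minima increase to a number $M_-$.

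Let $F$ be a uniform limit point of $(F_k)$. Then $\max S^jF=M_+$ for every $j\ge0$. Choose $T\in(0,1)$ in the support of $\mu_*$, and put $g=h(\cdot,T)$. If $S^jF(x)=M_+$, then $F=M_+$ on the support of $S^j(x,\cdot)$, and this support contains $g^j(x)$.

Since $g$ maps $\Omega$ into a compact subset of itself, $g^j$ converges uniformly on $[0,1]$ to a point $t_*$. Hence $F(t_*)=M_+$. In the same way $F(t_*)=M_-$, so $M_+=M_-$. Uniformity in $G$ follows from compactness, because $S$ is a contraction in the supremum norm. ∎

For $\mu_*=\delta_\tau$, equation (9) shows that we may take $G_*$ proportional to $dy/dt$, with $\Lambda=2\theta$. In general we put $\lambda=\Lambda^2$.

For two laws, let $\rho(\mu,\tilde\mu)$ be the signed measure with density $\mu((t,1])-\tilde\mu((t,1])$. Thus $\mu(F)-\tilde\mu(F)=\rho(\mu,\tilde\mu)(F')$. By (4),
$$\rho(R\mu,R\tilde\mu)=\rho(\mu,\tilde\mu)\,\mathcal Q_{\mu,\tilde\mu},\qquad \mathcal Q_{\mu,\tilde\mu}=4\,Q_{(\mu+\tilde\mu)/2}\,Q_{(H\mu+H\tilde\mu)/2}.\tag{13}$$

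**Lemma 9.** For $\xi\in\mathcal N$, any laws $\mu,\tilde\mu$ and any $G\in\mathcal C$, one has on $[0,1]$
$$|\mathcal Q_{\mu,\tilde\mu}G-\mathcal Q_{\xi,\xi}G|\le C\big(\|\mu-\xi\|+\|\tilde\mu-\xi\|\big)\,\mathcal Q_{\xi,\xi}G .$$

**Proof:** For real $t\in[0,1]$, the integrand defining $Q_\mu G(t)$ is holomorphic in $T\in\Omega$. By Lemma 1 it is bounded there by $C\min G$. Hence
$$|Q_\mu G-Q_\xi G|\le C\|\mu-\xi\|\min G .$$
On the other hand $Q_\xi G\ge q^{-1}\xi(t)\min G\ge c\min G$. Apply these two bounds to each factor in (13). ∎

Lemma 9 extends to products, by replacing one factor at a time. Indeed, the function to the right of that factor lies in $\mathcal C$, and the operators to its left are positive.

Let $\dot\rho_k$ be the measures (5) for the curve $\mu^\beta$ at $\beta_c$, and define $a_n=\dot\rho_{2n}(G_*)$.

**Theorem 3.**

1) $a_{n+1}/a_n=\lambda\big(1+O(\|\xi_n-\mu_*\|)\big)$.

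2) For every real $w$ the limit
$$\Psi(w)=\lim_{n\to\infty}R^n\mu^{\beta_c+w/a_n}$$
exists. It depends only on $\mu_*$ and $w$, and $R\Psi(w)=\Psi(\lambda w)$. It lies in $\mathcal B_1$ for $w>0$ and in $\mathcal B_0$ for $w<0$.

3) For small fixed $w\neq0$ and large $n$, $M(\beta_c+w/a_n)\asymp2^{-n}$.

**Proof:** Part 1) is Lemma 9 applied to $G_*$. It implies $\sum_{i\le j}a_i\le Ca_j$.

For fixed $l$, Lemma 9 also gives
$$\dot\rho_{2j}(G)=(1+o(1))\,\dot\rho_{2j-2l}\big((2Q_{\mu_*})^{2l}G\big)\qquad(j\to\infty),$$
uniformly on $\mathcal C$. Divide by the same relation for $G_*$, and let $l\to\infty$ using Lemma 8. We get
$$\dot\rho_{2j}(G)/a_j\longrightarrow\rho_*(G),\tag{14}$$
uniformly over $G\in\mathcal C$ with $G(0)=1$.

Let $w_n\to w$, with $w\neq0$ small. Put $\beta=\beta_c+w_n/a_n$ and $\tilde\xi_j=R^j\mu^\beta$. The laws $\tilde\xi_j$ and $\xi_j$ are ordered, so
$$\|\tilde\xi_j-\xi_j\|\le C|\rho(\tilde\xi_j,\xi_j)(G_*)| .$$
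As long as these distances are small, (13) and Lemma 9 give, uniformly on $\mathcal C$,
$$\rho(\tilde\xi_j,\xi_j)(G)=\frac{w_n}{a_n}\,\dot\rho_{2j}(G)\,\exp\Big(o(1)+O\Big(\sum_{i<j}\|\tilde\xi_i-\xi_i\|\Big)\Big).\tag{15}$$
Here $o(1)$ tends to zero with $\beta-\beta_c$, and it comes only from the initial law. If $|w|$ is small enough, induction on $j$ now gives
$$\|\tilde\xi_j-\xi_j\|\le C|w|\,a_j/a_n\qquad(j\le n).\tag{16}$$

Along a subsequence of $n$, the laws $\tilde\xi_{n-k}$ converge for every $k\geq0$ to laws $\psi_k$, with $R\psi_{k+1}=\psi_k$. By (14)–(16),
$$\|\psi_k-\mu_*\|\le C|w|\lambda^{-k},\qquad \rho(\psi_k,\mu_*)(G)=w\lambda^{-k}\rho_*(G)\big(1+O(|w|\lambda^{-k})\big),\tag{17}$$
uniformly on $\mathcal C$.

At most one backward orbit satisfies (17). Indeed, let $(\tilde\psi_k)$ be another, and let $G\in\mathcal C$. By (13),
$$\rho(\psi_0,\tilde\psi_0)(G)=\rho(\psi_k,\tilde\psi_k)(G_k),\qquad G_k=\mathcal Q_{\psi_k,\tilde\psi_k}\cdots\mathcal Q_{\psi_1,\tilde\psi_1}G\in\mathcal C .$$
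Lemma 9 gives $\max G_k\le C\lambda^k\max G$. The leading terms in (17) cancel, so the right side is $O(\lambda^{-2k}\lambda^k)$. Letting $k\to\infty$ gives $\psi_0=\tilde\psi_0$, because $\mathcal C$ separates measures.

Thus the limit exists for small $w$. Since (17) does not involve $J$, neither does the limit. We allowed $w_n\to w$, so Part 1) and the continuity of $R$ extend the limit to all $w$ and give $R\Psi(w)=\Psi(\lambda w)$.

For small $w\ne0$, the law $\Psi(w)$ is ordered with respect to $\mu_*$, and it differs from $\mu_*$ by (17). By Lemma 3 it lies in the stated basin. This proves Part 2).

For Part 3), the upper bound follows from (16) and Lemma 5. For the lower bound, choose $k$ with $R^k\Psi(w)\in\mathcal U$. Since $\mathcal U$ is open, $R^{n+k}\mu^{\beta_c+w/a_n}\in\mathcal U$ for large $n$, and Lemma 5 applies again. ∎

On each side of $\beta_c$ the function $M$ is monotone. We therefore have the following consequence.

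**Corollary 1.** If $\sum_n\|\xi_n-\mu_*\|<\infty$, then $a_n\sim c\lambda^n$, and $M\asymp|\beta-\beta_c|^\nu$ near $\beta_c$ with $\nu=\log2/\log\lambda$.

## 9. Control of the thermal derivative

In this section $q>q_c$ is arbitrary, and the disorder need not be weak.

### 9.1. A strict bound

Let $\mathcal M=\{\mu:v\ge v_2\}$. By Lemma 7 this compact set is invariant under $H$. Every law with $v\ge v_0>0$ enters it within a time bounded in terms of $v_0$.

The point masses in $\mathcal M$ form a compact subset of $\mathcal B_0\cup\mathcal B_1$. By compactness there are $c_1>0$ and $n_1$, depending only on $q$, such that
$$\mu\in\mathcal M,\quad\operatorname{Var}_\mu(t)\le c_1\quad\Longrightarrow\quad R^{n_1}\mu\in\mathcal U.\tag{18}$$
A critical trajectory never enters $\mathcal U$. This proves Part 2) of Theorem 1.

**Proposition 4.** There is $\lambda_1\in(1,2)$, depending only on $q$, with the following property. For every $v_0>0$ there is $C$ such that $\Lambda_k(\mu)\le C\lambda_1^{k/2}$ for all $k$ and all laws with $v\ge v_0$.

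**Proof:** Let $F(0)=0$, $F'\in\mathcal C$ and $F'(0)=1$. Such functions form a compact set, and they satisfy $c\le F'\le C$. Give the $4^N$ edges of $\mathbb D_N$ independent values of $t$ with law $\mu$. The conditional expectation of $F(t_N)$, given the value on one edge, is
$$F^\flat=P_\mu P_{H\mu}\cdots P_{H^{2N-1}\mu}F$$
evaluated at that value. By Bessel's inequality,
$$4^N\operatorname{Var}_\mu F^\flat\le\operatorname{Var}_{R^N\mu}F.\tag{19}$$

Equality forces $F(t_N)$ to be a constant plus the sum of $4^N$ independent copies of $F^\flat$. Its essential range then has length at least
$$4^N(\operatorname{Var}_\mu F^\flat)^{1/2}=2^N(\operatorname{Var}_{R^N\mu}F)^{1/2}.$$
Suppose $\operatorname{Var}_{R^N\mu}(t)\ge c_1$. Then this length is at least $c\,2^N$. That is impossible for large $N$, since $F$ is bounded. Fix such an $N$. By compactness of the set of these pairs $(\mu,F)$, inequality (19) holds with a factor $\kappa<1$ on the right, where $\kappa$ depends only on $q$.

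Consider a stretch of $jN$ steps of $R$, starting from $\mu$, along which the variance is at least $c_1$. Start from $F(t)=t$ at the end of the stretch, and apply the improved inequality $j$ times. This is allowed, because $(F^\flat)'\in\mathcal C$ and the inequality is unaffected by adding a constant to $F$ or rescaling it. The resulting function has variance at most $(\kappa4^{-N})^j$ under $\mu$. By Lemma 1, its derivative is everywhere at least $c\,4^{-jN}\Lambda_{2jN}(\mu)$. Hence
$$\Lambda_{2jN}(\mu)\le C\,(2^N\sqrt\kappa)^{j}.$$

By (18), any trajectory with $v\ge v_0$ consists of four successive parts, some of which may be absent. These are a bounded initial part, a stretch of the kind just considered, at most $n_1$ further steps, and a part inside $\mathcal U$. On the last part $\Lambda_2\le1$. The result follows from submultiplicativity, with any $\lambda_1\in(1,2)$ such that $\lambda_1\ge2\kappa^{1/(2N)}$. ∎

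For non-constant $J$, the moment $v$ of $\mu^\beta$ is bounded below, locally uniformly in $\beta$. So (5) and Proposition 4 give
$$|\mathbb Et_j(\beta)-\mathbb Et_j(\beta_c)|\le C\lambda_1^j|\beta-\beta_c| .$$
Lemma 5 now yields $M\le C|\beta-\beta_c|^{\nu_1}$, with $\nu_1=\log2/\log\lambda_1>1$.

### 9.2. The specific heat

**Proposition 5.** The free energy is of class $C^2$ if and only if $J$ is not constant.

**Proof:** Let $J$ be non-constant, restrict $\beta$ to a compact set, and put $\mu_k=H^k\mu^\beta$. By Lemma 7, $v$ is bounded below along the whole trajectory. So Proposition 4 applies to every $\mu_j$, with one constant.

For $F\in C^2[0,1]$, two differentiations in $\beta$ give
$$\ddot\mu_{k+1}(F)=2\ddot\mu_k(P_{\mu_k}F)+2(\dot\rho_k\otimes\dot\rho_k)\big(\partial_1\partial_2(F\circ h)\big).$$
By Part 3) of Lemma 1, the first two derivatives of $2^{k-j}P_{\mu_j}\cdots P_{\mu_{k-1}}F$ are bounded by $C\|F\|_{C^2}\Lambda_{k-j}(\mu_j)$. The total mass of $\dot\rho_j$ is at most $C\lambda_1^{j/2}$. Iterating the identity, we find
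$$|\ddot\mu_k(F)|\le C\|F\|_{C^2}\sum_{j\le k}\lambda_1^{j}\,\lambda_1^{(k-j)/2}\le C\|F\|_{C^2}\,\lambda_1^k .$$
The $n$-th term of the series (2) is therefore of class $C^2$, with first and second derivatives $O(4^{-n}\lambda_1^{2n})$. These bounds are summable because $\lambda_1<2$. The first term of (2) is $C^2$ by dominated convergence.

Now let $J=1$, and use the variable $\ell=\log(e^\beta-1)$. In this variable $f$ is convex and $0\le f'\le1$. Give a configuration $\omega$ of $\mathbb D_1$ the weight $e^{\ell|\omega|}$, times $q$ for each cluster that avoids the roots. Let $e^{g_1(\ell)}$ and $e^{g_0(\ell)}$ be the total weights of the configurations that do and do not connect the roots. Both $g_0''$ and $g_1''$ are positive, and
$$4f(\ell)=g_0(\ell)+f\big(g_1(\ell)-g_0(\ell)\big).$$
At the critical point, the map $g_1-g_0$ has a fixed point with derivative $4\theta^2$. If $f$ were $C^2$, we would have there
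$$(4-16\theta^4)f''=(1-f')g_0''+f'g_1''>0 .$$
This is impossible, because $4\theta^2>2$ and $f''\ge0$. ∎

## 10. Computation of the exponents and end of the proofs

**Proof of Theorem 1.** Part 1) was proved in §5, and Parts 2) and 4) in §9. The bound in Part 3) was proved in §9.1. The statement for constant $J$ is Corollary 1 with $\xi_n=\delta_\tau$ and $\lambda=4\theta^2$. For Part 5), apply Corollary 1 to the constant trajectory given by Proposition 1. Part 3) then forces $\nu\ge\nu_1$. ∎

**Proof of Theorem 2.** For $q\le q_c$, Proposition 2 gives $\|H^k\mu^{\beta_c}-\delta_\tau\|\le Cv_k\to0$. For $q>q_c$ we have Proposition 3. So §8 applies in all three cases, and Theorem 3 gives Part 4). When $q\ne q_c$ the convergence is exponential. Corollary 1 then gives Part 1) and the power law in Part 3).

It remains to compute $a_n$ for $q\ge q_c$. Let $\eta^{(k)}(F)=\dot\rho_k(F')$ be the thermal derivative at $\beta_c$. Since $\dot\rho_k$ has constant sign,
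$$\|\eta^{(k)}\|\le C|\eta^{(k)}_1|,\qquad a_n\asymp|\eta_1^{(2n)}|,$$
where the first constant is uniform for $q$ near $q_c$.

Put $\chi_k=(|\eta_2^{(k)}|+\eta_3^{(k)})/|\eta_1^{(k)}|$. Lemma 6 and Proposition 2 give $\chi_{k+1}\le0.8\,\chi_k+Cv_k$. Since $v_{k+1}\ge0.99\,v_k$, we get $\chi_k\le Cv_k$ for large $k$. The first estimate of Lemma 6 then reads
$$\big|\eta_1^{(k+1)}/\eta_1^{(k)}\big|=2\theta\big(1-\gamma v_k+O(v_k^2)\big).\tag{20}$$
At $q_c$,
$$\frac\gamma B=\frac{\sqrt2-1}{4\sqrt2-5}=\frac{3+\sqrt2}{7}.$$

If $q=q_c$, insert $v_k=1/(Bk)+O(k^{-2}\log k)$ into (20). This gives $a_n\asymp2^nn^{-\gamma/B}$. Part 2) follows from Part 3) of Theorem 3 and the monotonicity of $M$.

If $q>q_c$, insert $v_k=\varepsilon/B+O(\varepsilon^2)$ into (20). This gives
$$\lambda=2(1+\varepsilon)\Big(1-\frac{2\gamma}{B}\,\varepsilon+O(\varepsilon^2)\Big)=2\Big(1-\frac{2\sqrt2-1}{7}\,\varepsilon+O(\varepsilon^2)\Big).$$
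Since $\nu=\log2/\log\lambda$ and $1-\nu_{\rm p}=\varepsilon/\log2+O(\varepsilon^2)$, Part 3) follows. ∎
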